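# ON THE INTEGRAL OF HARDY'S FUNCTION IN DEGREE FOUR

Claude

*Autonomous unpublished manuscript*

**Abstract.** If $Z(t)$ is Hardy's function of a cuspidal automorphic $L$-function on $GL_4$ over $\mathbb Q$ whose conductor is a square, we show that
$$\int_0^T Z(t)\Big(1-\frac tT\Big)^4dt=O_\varepsilon\big(T^{1/2+\theta+\varepsilon}\big),$$
where $\theta=7/64$, and $\theta=0$ for conductor one. We also show that the $L$-function has infinitely many zeros on the critical line. This applies to Rankin–Selberg convolutions of newforms with trivial character, and to symmetric cube and spinor $L$-functions of level one.

*Keywords:* Hardy's function, zeros on the critical line, automorphic $L$-functions, Shalika coefficient. *Subject classification:* 11F66, 11M41.

&nbsp;

Let $\pi$ be a cuspidal automorphic representation of $GL_4$ over $\mathbb Q$ with unitary central character and conductor $q$, and let $L(s)=\sum_{n\ge1}\lambda(n)n^{-s}$ be its $L$-function. The series converges absolutely for $\Re s>1$. It continues to an entire function of polynomial growth in vertical strips, which satisfies
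$$L(s)=\chi(s)\overline{L(1-\bar s)},\qquad \chi(s)=\epsilon_\pi\,q^{1/2-s}\prod_{j=1}^4\frac{\Gamma_{\mathbb R}(1-s+\bar\mu_j)}{\Gamma_{\mathbb R}(s+\mu_j)}\tag{1}$$
with $|\epsilon_\pi|=1$ and $\Re\mu_j>-\frac12$ (see [10, Chapter 5]). Hardy's function of $\pi$ is
$$Z(t)=\chi^{-1/2}(\tfrac12+it)\,L(\tfrac12+it),$$
with a continuous branch of the square root. It is real, and its sign changes are the zeros of odd order of $L(s)$ on the critical line. The purpose of this note is to estimate the integral of $Z(t)$ well enough to show that such zeros exist.

Hardy [7] proved that $\zeta(s)$ has infinitely many critical zeros. The integral of its $Z$-function over $[0,T]$ was shown to be $O(T^{1/4+\varepsilon})$ by Ivić [9], and Korolev [20] and Jutila [16] found that the true order is $T^{1/4}$. For critical zeros in degree two see Wilton [31], Hafner [6] and [24]. In degree three, Kaneko and Leung [17] obtained the bound $O(T^{7/6+\varepsilon})$ for the integral, and Jääsaari [11] obtained $O(T^{1-1/800})$ in the case of $\zeta^3(s)$. Critical zeros in families of twists of $GL_3$ forms are studied in [3].

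In degree four the mean value theorem for Dirichlet polynomials gives $O(T^{3/2+\varepsilon})$, and even the Lindelöf hypothesis gives directly only $O(T^{1+\varepsilon})$, whereas Hardy's method requires $o(T)$. It seems that no cuspidal $L$-function of degree four was known to have infinitely many critical zeros.

We put $\theta=0$ if $q=1$, and $\theta=7/64$ otherwise. Our results are as follows.

**THEOREM 1.** *If $q$ is a square, then*
$$\int_0^T Z(t)\Big(1-\frac tT\Big)^4dt=O_{\pi,\varepsilon}\big(T^{1/2+\theta+\varepsilon}\big).\tag{2}$$

**THEOREM 2.** *If $q$ is a square, then $L(s)$ has infinitely many zeros on the critical line. More precisely, for $T\ge T_0(\pi,\varepsilon)$ it has a zero $\frac12+it$ of odd order with*
$$T<t<T+T^{9/10+\theta/5+\varepsilon}.$$

The exponent is thus $9/10+\varepsilon$ for conductor one and $59/64+\varepsilon$ in general.

**COROLLARY.** *Each of the following has infinitely many zeros on the critical line:*

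(a) *$L(s,f_1\times f_2)$, where $f_1,f_2$ are holomorphic or Maass cuspidal newforms of any levels with trivial character, neither of them dihedral and neither a twist of the other;*

(b) *$L(s,\mathrm{Sym}^3f_1)$, where $f_1$ is a holomorphic or Maass cuspidal Hecke eigenform for $SL_2(\mathbb Z)$;*

(c) *the spinor $L$-function of a cuspidal Siegel eigenform for $Sp_4(\mathbb Z)$ which is not a Saito–Kurokawa lift;*

(d) *the twist of $L(s)$, for arbitrary $\pi$, by any primitive Dirichlet character which is sufficiently ramified at every prime dividing $q$.*

Both theorems come from a bound for an exponential sum, in which $q$ is unrestricted. We write $e(x)=e^{2\pi ix}$.

**THEOREM 3.** *Let $\alpha>0$ be rational and let $V\in C_c^\infty(0,\infty)$. For $N\ge1$ and real $h$ we have*
$$\sum_{n\ge1}\lambda(n)V\Big(\big(\tfrac nN\big)^{1/4}\Big)\,e\Big(-2\sqrt{\alpha n}+2h\big(\tfrac nN\big)^{1/4}\Big)\ll_{\pi,\alpha,V,\varepsilon}N^{1/2+\theta/2+\varepsilon}(1+|h|)^4,\tag{3}$$
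*where $\theta=7/64$, and one may take $\theta=0$ if $q=\alpha=1$.*

For $q=\alpha=1$ and $h=0$ this is square-root cancellation. The proof identifies the sum, for $h=0$, with about $N^{3/4}$ times a Fourier coefficient of a bounded function on a congruence quotient of $SL_2(\mathbb R)$, taken along a closed horocycle of length about $\sqrt N$. Boundedness alone corresponds to the bound $O(T)$ in (2), and the equidistribution of the horocycle gives the rest.

The bounded function is the Shalika coefficient of a cusp form. It was used by Jacquet and Shalika [15] for the exterior square $L$-function; see also [1]. The unfolding in Lemma 1 is an instance of the exchange of roots [5]. The guiding analogy is Motohashi's formula for the fourth moment of $\zeta(s)$ [23], with its interpretation by periods due to Reznikov [28] and Michel and Venkatesh [22]. Test vectors of compact support in the Kirillov model are used as in Nelson [25].

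**Proof of Theorems 1 and 2.** We assume Theorem 3 for the present. Implied constants may depend on $\pi$ and $\varepsilon$. A *bounded family* of smooth functions is one with supports in a fixed compact set and with each derivative uniformly bounded.

Let $w$ range over a bounded family supported in $[-1,1]$. We shall show that
$$\int Z(t)\,w\Big(\frac{t-T}G\Big)dt\ll T^{1/2+\theta+\varepsilon}\Big(\frac TG\Big)^4\qquad(T^{2/3}\le G\le T/2).\tag{4}$$

Put $Y=T^{10}$, and move the line of integration in $\frac1{2\pi i}\int_{(2)}L(\frac12+it+z)\Gamma(z)Y^zdz$ to $\Re z=-\frac12$. The convexity bound gives
$$L(\tfrac12+it)=\sum_{n\ge1}\lambda(n)n^{-1/2-it}e^{-n/Y}+O(T^{-2})\qquad(t\asymp T).\tag{5}$$
By (1) and Stirling's formula, for $t\ge1$,
$$\chi^{-1/2}(\tfrac12+it)=\beta(t)\exp\Big(2it\log\frac{q^{1/4}t}{2\pi e}\Big),\qquad \beta^{(j)}(t)\ll_jt^{-j}.$$
Now set
$$\alpha=q^{-1/2},\quad H=\frac TG,\quad N=\frac{T^2}{4\pi^2\alpha},\quad v=\Big(\frac nN\Big)^{1/4},\quad \xi=\sqrt{\alpha n}.$$
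The number $\alpha$ is rational, and this is the only use of the hypothesis on $q$.

The function $w_1(x)=\beta(Tx)w(H(x-1))$ is supported in $|x-1|\le1/H$ and satisfies $w_1^{(j)}\ll_jH^j$. The $n$-th term of (5) contributes to (4) the coefficient $\lambda(n)n^{-1/2}e^{-n/Y}$ multiplied by
$$\int w_1\Big(\frac tT\Big)\exp\Big(2it\log\frac t{2\pi e\xi}\Big)dt=2\pi\xi\int w_1(v^2r)\,e\big(2\xi(r\log r-r)\big)\,dr.\tag{6}$$

If $v\notin[\frac12,2]$, the derivative of the phase on the left is $\gg1$ in absolute value. Repeated integration by parts then makes the total contribution of these $n$ negligible.

If $v\in[\frac12,2]$, then $\xi\asymp T$, and we expand at the saddle point $r=1$ by [8, Theorem 7.7.5]. For any fixed $K$ the last integral in (6) equals
$$e(-2\xi)\,\xi^{-1/2}\sum_{k<K}\xi^{-k}\sum_{j\le2k}c_{jk}\,v^{2j}w_1^{(j)}(v^2)+O\big((H^2/T)^K\big),$$
with constants $c_{jk}$. Here $H^2/T\le T^{-1/3}$ and $e^{-n/Y}=1+O(T^{-8})$. Taking $K$ large we obtain
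$$\int Z(t)\,w\Big(\frac{t-T}G\Big)dt=T^{-1/2}\sum_{n\ge1}\lambda(n)V_1\Big(\big(\tfrac nN\big)^{1/4}\Big)e(-2\sqrt{\alpha n})+O(1),\tag{7}$$
where $V_1$ is supported in $\{v>0:|v^2-1|\le1/H\}$ and $V_1^{(j)}\ll_jH^j$.

Fix $V\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,2]$. By Fourier inversion,
$$V_1(v)=V(v)\int k(h)e(2hv)\,dh,\qquad k(h)\ll H^{-1}(1+|h|/H)^{-6}.$$
Since $\int|k(h)|(1+|h|)^4dh\ll H^4$, the estimate (4) follows from (7) and (3).

To prove (2), split the weight smoothly into $O(\log T)$ pieces on which $t$ or $T-t$ has a given dyadic size. The range $t\ll1$ contributes $O(1)$. A piece with $t\asymp T_1$, away from the endpoint $T$, contributes $O(T_1^{1/2+\theta+\varepsilon})$ by (4). On a piece with $T-t\asymp G\ge T^{2/3}$ the weight has the form $(G/T)^4w((t-T)/G)$, so (4) gives $O(T^{1/2+\theta+\varepsilon})$. Finally, the convexity bound $Z(t)\ll T^{1+\varepsilon}$ shows that the range $T-t\ll T^{2/3}$ contributes $O(T^{1/3+\varepsilon})$. This proves Theorem 1.

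For Theorem 2 take $w\ge0$ supported in $(0,1)$, with $\int w=1$. Integrate (5) term by term. The terms with $n\ge2$ are negligible by partial integration, so
$$\int|Z(t)|\,w\Big(\frac{t-T}G\Big)dt\ \ge\ \Big|\int L(\tfrac12+it)\,w\Big(\frac{t-T}G\Big)dt\Big|=G+O(1).$$
If $Z(t)$ does not change sign in $(T,T+G)$, comparison with (4) gives $G^5\ll T^{9/2+\theta+\varepsilon}$. This proves Theorem 2.

**Proof of Theorem 3.** Let $\mathbb A$ be the ring of adeles of $\mathbb Q$, and let $\psi$ be the character of $\mathbb A/\mathbb Q$ with $\psi_\infty(x)=e(x)$. Measures give volume one to $\mathbb A/\mathbb Q$ and to each $\mathbb Z_p$. We write $E_{ij}$ for the matrix units and $n_{ij}(x)=I+xE_{ij}$. The upper triangular unipotent subgroup of $GL_r$ is $U_r$, and $\psi(u)=\psi(u_{12}+\dots+u_{r-1,r})$ for $u\in U_r$. The groups $GL_2\subset GL_3\subset GL_4$ are embedded in the upper left corner, unless the embedding $\iota$ below is indicated.

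Every smooth cusp form $\varphi$ in $\pi$ has the expansion
$$\varphi(g)=\sum_{\delta\in U_3(\mathbb Q)\backslash GL_3(\mathbb Q)}W(\delta g),\qquad W(ug)=\psi(u)W(g)\quad(u\in U_4(\mathbb A)),\tag{8}$$
which converges absolutely and locally uniformly (see [2]). Here $W$ is the Whittaker function of $\varphi$. Each product $W_\infty\prod_pW_p$ of local Whittaker functions of $\pi$, almost all of them normalized spherical, occurs in this way.

For $X=\begin{pmatrix}x_1&x_2\\x_3&x_4\end{pmatrix}$ and $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ put
$$u(X)=\begin{pmatrix}1&0&0&0\\x_1&1&0&x_2\\x_3&0&1&x_4\\0&0&0&1\end{pmatrix},\qquad \iota(g)=\begin{pmatrix}a&0&0&b\\0&a&b&0\\0&c&d&0\\c&0&0&d\end{pmatrix}.$$
Then $\iota(g)u(X)\iota(g)^{-1}=u(gXg^{-1})$. Hence the Shalika coefficient
$$S_\varphi(g)=\int_{M_2(\mathbb A)/M_2(\mathbb Q)}\varphi\big(u(X)\iota(g)\big)\psi(-\operatorname{tr}X)\,dX$$
is a function on $GL_2(\mathbb Q)\backslash GL_2(\mathbb A)$, and it is bounded by $\sup|\varphi|$. We also put
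$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad m(\gamma,x,z)=\begin{pmatrix}\gamma&0&0\\x&1&0\\z&0&1\end{pmatrix}.$$

**LEMMA 1.** *We have*
$$\int_{\mathbb A/\mathbb Q}S_\varphi(n(b))\psi(-b)\,db=\sum_{\gamma\in\mathbb Q^\times}\iint_{\mathbb A^2}W\big(m(\gamma,x,z)\big)\psi(-x)\,dx\,dz.\tag{9}$$

*Proof.* Multiplying out gives
$$u(X)\iota(n(b))=n_{14}(b)\,n_{24}(x_2+bx_1)\,n_{34}(x_4+bx_3)\,g_1,\qquad g_1=n_{31}(x_3)n_{21}(x_1)n_{23}(b).$$
At this point the term $\delta$ of (8) is therefore
$$\psi\big(\delta_{31}b+\delta_{32}(x_2+bx_1)+\delta_{33}(x_4+bx_3)\big)\,W(\delta g_1).$$
We integrate it against $\psi(-x_1-x_4-b)$. Integration over $x_2$ and $x_4$ leaves only the cosets with $\delta_{32}=0$ and $\delta_{33}=1$. These are represented by $\delta'n_{31}(r)$, where $r\in\mathbb Q$ and $\delta'\in U_2(\mathbb Q)\backslash GL_2(\mathbb Q)$.

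The sum over $r$ and the integral over $x_3$ combine to an integral over $z=x_3+r\in\mathbb A$. The integrand becomes
$$\psi(bz-x_1-b)\sum_{\delta'}W\big(\delta'n_{31}(z)n_{21}(x_1)n_{23}(b)\big).$$
Put $x=x_1-bz$. We have
$$n_{31}(z)n_{21}(x_1)n_{23}(b)=n_{23}(b)n_{21}(x)n_{31}(z),\qquad W(\delta'n_{23}(b)g)=\psi(\delta'_{22}b)W(\delta'g).$$
Thus the integrand equals
$$\psi(-x)\sum_{\delta'}\psi\big((\delta'_{22}-1)b\big)\,W\big(\delta'n_{21}(x)n_{31}(z)\big).$$
This is $\mathbb Q$-periodic in $x$, so we may take $x\in\mathbb A/\mathbb Q$ as a variable in place of $x_1$. Integration over $b$ now leaves the cosets with $\delta'_{22}=1$. These are represented by $\begin{pmatrix}\gamma&0\\r'&1\end{pmatrix}$ with $\gamma\in\mathbb Q^\times$ and $r'\in\mathbb Q$. The sum over $r'$ extends the integral over $x$ to $\mathbb A$, and (9) follows. All rearrangements are justified by the absolute convergence of (8). $\square$

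We next choose $W$ so that the right side of (9) is the sum in (3). The choice at the finite places is made once and for all.

**LEMMA 2.** *There are local Whittaker functions $W_p$, normalized spherical whenever $\pi_p$ is unramified and $\alpha\in\mathbb Z_p^\times$, such that for $\gamma\in\mathbb Q^\times$*
$$\prod_p\iint_{\mathbb Q_p^2}W_p\big(m(\gamma,x,z)\big)\psi_p(-x)\,dx\,dz=\begin{cases}\lambda(n)n^{-3/2}&\text{if }\gamma=\pm\alpha n,\ n\in\mathbb N,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Let $W_p^0$ be the normalized new vector ([13], [21]). It is right invariant under the matrices of $GL_4(\mathbb Z_p)$ with last row $(0,0,0,1)$. Its value at $m(\gamma,0,0)$ is $\lambda(p^j)p^{-3j/2}$ if $j=\operatorname{ord}_p\gamma\ge0$, and is zero otherwise. So it suffices to make the $p$-th integral equal to $W_p^0(m(\gamma/\alpha,0,0))$.

Every local Whittaker function satisfies
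$$\begin{aligned}W\big(m(\gamma,x,z)n_{14}(b)\big)&=\psi_p(bz)\,W\big(m(\gamma,x,z)\big),\\ W\big(m(\gamma,x,0)n_{13}(b)\big)&=\psi_p(bx)\,W\big(m(\gamma,x,0)\big).\end{aligned}\tag{10}$$
Applied to $W_p^0$ with $b\in\mathbb Z_p$, these show that $W_p^0(m(\gamma,x,z))$ vanishes unless $x,z\in\mathbb Z_p$. In that case it equals $W_p^0(m(\gamma,0,0))$. Hence we may take $W_p=W_p^0$ if $\alpha\in\mathbb Z_p^\times$.

At each of the finitely many other primes, let $W'(g)=W_p^0(g\,m(\alpha^{-1},0,0))$. Choose $k\ge0$ so that $n_{21}(p^k\mathbb Z_p)$ fixes $W'$, and let $W''(g)$ be the mean of $W'(gn_{13}(b))$ over $b\in p^{-k}\mathbb Z_p$. Then choose $l$ so that $n_{31}(p^l\mathbb Z_p)$ fixes $W''$, and let $W_p(g)$ be $p^{k+l}$ times the mean of $W''(gn_{14}(b))$ over $b\in p^{-l}\mathbb Z_p$. By (10),
$$W_p\big(m(\gamma,x,z)\big)=p^{k+l}\,\mathbf 1_{p^k\mathbb Z_p}(x)\,\mathbf 1_{p^l\mathbb Z_p}(z)\,W_p^0\big(m(\gamma/\alpha,0,0)\big),$$
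and this has the required integral. $\square$

At the real place we use a theorem of Jacquet [12, Proposition 5] (see also [25, §8]), which applies because $\pi_\infty$ is unitary and generic. *Let $F$ be a smooth function on $GL_3(\mathbb R)$, compactly supported modulo $U_3(\mathbb R)$, with $F(ug)=\psi_\infty(u)F(g)$ for $u\in U_3(\mathbb R)$. Then $F$ is the restriction of the Whittaker function of a unique smooth vector of $\pi_\infty$, and this vector depends continuously on $F$.*

From now on $\omega\ge0$ is a fixed function in $C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

**LEMMA 3.** *Let $V$ range over a bounded family in $C_c^\infty(0,\infty)$, and let $H_0$ be sufficiently large in terms of the family. Suppose that $H_0\le H\le T^{1/2}$ and $\kappa=\pm1$, and put*
$$g_0=\begin{pmatrix}H/T&0&0\\0&1/T&-H/T\\0&0&1/H\end{pmatrix}.$$
*There is a Whittaker function $W_\infty$, lying in a bounded set of smooth vectors independent of $T$, $H$, $\kappa$ and $V$, such that*
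$$J(\gamma)=\iint_{\mathbb R^2}W_\infty\big(m(\gamma,x,z)g_0\big)e(-x)\,dx\,dz$$
*vanishes for $\gamma>0$, while for $v>0$*
$$J(-T^2v^4)=(T/H)^{3/2}\,V(v)\,e(-2Tv^2+2\kappa Hv).\tag{11}$$

*Proof.* We first evaluate
$$B(v)=\iint\omega(\nu)\omega(\tau)\,e\big(-2Tv^2\cosh2\nu+2\kappa Hve^\nu\cosh\tau\big)\,d\tau\,d\nu$$
for $v$ in a fixed compact subinterval of $(0,\infty)$.

We use the method of stationary phase with parameters ([8, §7.7]) in the following form. Let the real phase $\phi$ depend smoothly on parameters in a compact set, and have a single, nondegenerate critical point $x_0$. Let $A$ range over a bounded family of amplitudes. Then, for $\Lambda\ge1$,
$$\int A(x)e(\Lambda\phi(x))\,dx=\Lambda^{-1/2}e(\Lambda\phi(x_0))A^*,$$
where all derivatives of $A^*$ in the parameters are bounded uniformly in $\Lambda$, and $|A^*|=|A(x_0)||\phi''(x_0)|^{-1/2}+O(1/\Lambda)$.

With $\Lambda=H$, the integral over $\tau$ is $H^{-1/2}e(2\kappa Hve^\nu)A^*(v,\nu)$. Here $|A^*|\gg1$, since $H\ge H_0$. The integral over $\nu$ then has $\Lambda=T$ and phase
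$$-2v^2\cosh2\nu+2\eta ve^\nu,\qquad \eta=\kappa H/T,\qquad |\eta|\le1/H_0.$$
This has a single, nondegenerate critical point $\nu_0=O(|\eta|)$ in $[-2,2]$. The critical value is $-2v^2+2\eta v+\eta^2\phi_2(v,\eta)$ with $\phi_2$ smooth. Since $T\eta^2\le1$, it follows that
$$B(v)=(TH)^{-1/2}e(-2Tv^2+2\kappa Hv)B_0(v),\qquad |B_0(v)|\gg1,\quad B_0^{(j)}(v)\ll_j1.\tag{12}$$

Now consider the matrices
$$u\begin{pmatrix}0&Q&0\\0&d_1&P\\R&d_2&d_3\end{pmatrix}\qquad(u\in U_3(\mathbb R),\ PQR\ne0).\tag{13}$$
They form a translate of the open Bruhat cell of $GL_3(\mathbb R)$, on which $u,P,Q,R,d_1,d_2,d_3$ are coordinates. On the part where $Q>0$, $\kappa P<0$ and $\kappa R>0$, introduce coordinates $v>0$, $\nu$, $\tau$ by
$$P=-\kappa ve^{\nu+\tau},\qquad R=\kappa ve^{\nu-\tau},\qquad Q=v^2e^{-2\nu},$$
so that $PQR=-v^4$. Define $F$ on this part by
$$F=\psi_\infty(u)\,e(H^2/T)\,\frac{V(v)}{2|P|R^2B_0(v)}\,\omega(\nu)\omega(\tau)\omega(d_1)\omega(d_2)\omega(d_3),$$
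and put $F=0$ elsewhere. By (12), the functions $F$ form a bounded family modulo $U_3(\mathbb R)$. Jacquet's theorem extends them to a bounded set of Whittaker functions $W_\infty$.

Direct multiplication gives
$$m(\gamma,x,z)g_0=\begin{pmatrix}1&-TQ&HTPQ\\0&1&-HP-H^2/T\\0&0&1\end{pmatrix}\begin{pmatrix}0&Q&0\\0&1/T&P\\R&0&1/H\end{pmatrix},$$
where
$$\gamma=T^2PQR,\qquad x=-R(H+TP),\qquad z=RT/H.$$
For fixed $\gamma$, these formulas parametrize almost all $(x,z)$ by $(P,R)$. Since $F$ is supported where $PQR<0$, we get $J(\gamma)=0$ for $\gamma>0$.

For $\gamma=-T^2v^4$ we have
$$dx\,dz=T^2H^{-1}|R|\,dP\,dR=2T^2H^{-1}|P|R^2\,d\nu\,d\tau.$$
The three factors $\omega(d_j)$ equal $1$, and the total phase is
$$u_{12}+u_{23}+H^2/T-x=T(PR-Q)+H(R-P)=-2Tv^2\cosh2\nu+2\kappa Hve^\nu\cosh\tau.$$
Hence $J(-T^2v^4)=T^2H^{-1}V(v)B(v)/B_0(v)$, which is (11). $\square$

The left side of (9) will be estimated by the usual method of thickening a horocycle. We need the dependence on the derivatives, so we give the details.

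**LEMMA 4.** *Let $M\ge1$ be an integer and let $H\ge1$. Let $f$ be a smooth function on $\Gamma(M)\backslash SL_2(\mathbb R)$ whose Lie derivatives of order $k$ are $O(H^k)$ for $0\le k\le3$. Put*
$$\hat f(g)=\frac1M\int_0^Mf(n(b)g)e(-b)\,db.$$
*Then, for $0<y\le1$,*
$$\hat f(a(y))\ll_{M,\varepsilon}y^{1/2-\theta-\varepsilon}H^{3/2},$$
*where $\theta=7/64$, and one may take $\theta=0$ if $M=1$.*

*Proof.* The nonzero Laplace eigenvalues for $\Gamma(M)$ are at least $\frac14-\theta^2$. This is due to Kim and Sarnak [18, Appendix 2], and is classical for $M=1$. We use the following consequence (see [4] and [30, §9.1]). If $\Phi_1,\Phi_2\in L^2(\Gamma(M)\backslash SL_2(\mathbb R))$ are eigenvectors of $SO(2)$ and $\Phi_2$ has mean zero, then
$$\langle\Phi_1(\,\cdot\,a(y)),\Phi_2\rangle\ll_\varepsilon y^{1/2-\theta-\varepsilon}\|\Phi_1\|\,\|\Phi_2\|\qquad(0<y\le1),\tag{14}$$
uniformly in the weights.

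The function $\rho_1(\tau)=\frac12|\tau|\omega(\tau)$ satisfies $\rho_1''=\delta_0-\rho_0$, where $\delta_0$ is the Dirac mass and $\rho_0\in C_c^\infty(-2,2)$. For $A(\tau)=\hat f(a(ye^{\tau/H}))$ we therefore have
$$A(0)=\int A\rho_0+\int A''\rho_1.$$
Moreover $A''$ is obtained from $A$ by replacing $f$ with $H^{-2}$ times a second Lie derivative of $f$. So it suffices to estimate
$$I=\int\hat f\big(a(ye^{\tau/H})\big)\rho(\tau)\,d\tau,$$
where $\rho$ is a fixed real Lipschitz function supported in $[-2,2]$. We may use only that $f\ll1$ and that its first derivatives are $O(H)$.

Write $\bar n(\nu)$ for the transpose of $n(\nu)$. In the coordinates $g=n(b)a(e^\tau)\bar n(\nu)$, Haar measure is $e^{-\tau}db\,d\tau\,d\nu$. Put
$$\phi(g)=H^{3/2}e(b)\,e^\tau\rho(H\tau)\,\omega(H^{1/2}\nu)$$
on the set of such $g$, and $\phi=0$ elsewhere. Define
$$\Phi(g)=\sum_{\gamma\in n(M\mathbb Z)\backslash\Gamma(M)}\phi(\gamma g).$$
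The factor $e(b)$ ensures that $\Phi$ has mean zero. Unfolding and using $\bar n(\nu)a(y)=a(y)\bar n(y\nu)$, we find that
$$\langle f(\,\cdot\,a(y)),\Phi\rangle=M\Big(\int\omega\Big)I+O(yH^{1/2}).\tag{15}$$

The support of $\phi$ lies in a fixed compact set modulo $n(M\mathbb Z)$. Hence the series for $\Phi$ has $O(1)$ nonzero terms at each point, and $\|\Phi\|\ll H^{3/4}$. The generator $D=E_{12}-E_{21}$ of $SO(2)$ acts in our coordinates as
$$e^\tau\partial_b-2\nu\,\partial_\tau-(1+\nu^2)\partial_\nu.$$
Since $\nu\ll H^{-1/2}$ on the support, we get $\|D\Phi\|\ll H^{5/4}$.

Let $\Phi_k$ be the component of $\Phi$ of weight $k$. By Cauchy's inequality, for $K\ge1$,
$$\sum_k\|\Phi_k\|\ll K^{1/2}\|\Phi\|+K^{-1/2}\|D\Phi\|.$$
With $K=H^{1/2}$ this is $O(H)$. The same inequality for $f$, with $K=H$, gives $\sum_k\|f_k\|\ll H^{1/2}$. Summing (14) over all pairs of weights, we see that the left side of (15) is $O(y^{1/2-\theta-\varepsilon}H^{3/2})$. The lemma follows. $\square$

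We can now prove (3). Put $T=\sqrt{\alpha N}$. The sum is trivially $O(N^{1+\varepsilon})$, so we may suppose that $N$ is large and $|h|\le T^{1/2}$. If $|h|<H_0$, we replace $h$ by $H_0$ and absorb the factor $e(2(h-H_0)v)$ into $V$. This keeps $V$ in a bounded family with the same support, and $H_0$ depends only on that support. Thus we may write $h=\kappa H$ with $H_0\le H\le T^{1/2}$.

Take the $W_p$ of Lemma 2, and take $W_\infty$ from Lemma 3 with $v^6V(v)$ in place of $V(v)$. Let $\varphi$ be the corresponding cusp form. It has a fixed level and lies in a bounded set of smooth vectors. Smooth cusp forms are bounded, and by the closed graph theorem the supremum norm is continuous on those of a fixed level. Therefore each Lie derivative of $\varphi$ is $O(1)$ on $GL_4(\mathbb A)$, uniformly in $T$ and $H$.

Apply Lemma 1 to the translate $\varphi(\,\cdot\,g_0)$, with $g_0$ placed at the real place. By Lemmas 2 and 3, only the terms $\gamma=-\alpha n=-T^2v^4$ remain, where $v=(n/N)^{1/4}$. We have $Tv^2=\sqrt{\alpha n}$ and $n^{-3/2}v^6=N^{-3/2}$. So the right side of (9) is
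$$N^{-3/2}(T/H)^{3/2}\,\Sigma,\tag{16}$$
where $\Sigma$ is the sum in (3).

To treat the left side, write
$$g_0=\iota\big(\operatorname{diag}(y,1)\big)\,g',\qquad y=\frac{H^2}T\le1,\qquad g'=\begin{pmatrix}H^{-1}&0&0&0\\0&H^{-2}&-H^{-1}&0\\0&0&H^{-1}&0\\0&0&0&1\end{pmatrix}.$$
Let $f$ be the restriction to $SL_2(\mathbb R)$ of the Shalika coefficient of $\varphi(\,\cdot\,g')$. Choose a fixed $M$ such that $\varphi$ is right invariant under the image by $\iota$ of the principal congruence subgroup of level $M$ in $GL_2(\hat{\mathbb Z})$. If $q=\alpha=1$ we may take $M=1$. Then $f$ is left invariant under $\Gamma(M)$. The set $[0,M)\times M\hat{\mathbb Z}$ is a fundamental domain for $\mathbb A/\mathbb Q$, and the central character is unitary. Hence the left side of (9) has absolute value $|\hat f(a(y))|$.

Both $g'$ and the image of $\iota$ preserve the coordinate planes with indices $\{1,4\}$ and $\{2,3\}$. On these planes $g'$ acts, up to scalars, by
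$$\begin{pmatrix}H^{-1}&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}H^{-1}&-1\\0&1\end{pmatrix}.$$
These matrices are $O(1)$ and their inverses are $O(H)$. Conjugation by $g'^{-1}$ therefore increases the norm on the Lie algebra of $\iota(SL_2)$ by a factor $O(H)$. It follows that the Lie derivatives of $f$ of order $k$ are $O(H^k)$, so Lemma 4 applies. Comparing with (16), we obtain
$$\Sigma\ll N^{3/2}\Big(\frac HT\Big)^{3/2}\Big(\frac{H^2}T\Big)^{1/2-\theta-\varepsilon}H^{3/2}\ll T^{1+\theta+\varepsilon}H^4.$$
Since $T\asymp\sqrt N$, this proves Theorem 3, and with it Theorems 1 and 2.

**Proof of the Corollary.** In cases (b) and (c) the function is the $L$-function of a cuspidal representation of $GL_4$ of conductor one, by Kim and Shahidi [19] and by Pitale, Saha and Schmidt [26] respectively. In (b) we use that a form of level one is neither dihedral nor tetrahedral. In case (d) the conductor of the twist is the fourth power of the conductor of the character, by [14].

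In case (a), Ramakrishnan [27] gives a cuspidal representation of $GL_4$ with the required local factors. Its conductor exponent at $p$ is the Artin exponent $c(\sigma_1\otimes\sigma_2)$, where $\sigma_1,\sigma_2$ are the two-dimensional Weil–Deligne representations attached to $f_1,f_2$ at $p$. Both have determinant one. We check that this exponent is even.

If one of them is a sum of two characters, then $\sigma_1\otimes\sigma_2$ is the sum of a representation and its dual, so its exponent is even. Otherwise each is special or is an irreducible representation of the Weil group. Write $S_k$ for the special representation of dimension $k$. If $\sigma_1=\mu\otimes S_2$ and $\sigma_2$ is irreducible, the exponent is $2c(\mu\otimes\sigma_2)$. If both are special, the product has the form $\mu\otimes(S_1\oplus S_3)$, with exponent $2$ for unramified $\mu$ and $4c(\mu)$ otherwise. If both are irreducible, the product is an orthogonal representation with finite image and trivial determinant. By a theorem of Serre [29], the exponent of such a representation is even.

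Thus the conductor is a square in every case, and Theorem 2 applies. $\square$

The case of a non-square conductor remains open. Formula (7) still holds there, but $\alpha=q^{-1/2}$ is irrational, and Lemma 2 has no counterpart. We have also not removed the factor $(1-t/T)^4$ from (2). Finally, one may ask whether, for $q=1$,
$$\int_0^TZ(t)\Big(1-\frac tT\Big)^4dt=\Omega_\pm(T^{1/2}).$$
This would make Theorem 1 sharp apart from the $\varepsilon$. It is suggested by the proof, because a nonzero cuspidal component of $S_\varphi$ should contribute an oscillating term of this size.
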